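\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbf X}
\newcommand{\slp}{\mathcal L}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Dom}{Dom}

\title{Harmonic numbers and sharp Gevrey regularity\\ along H\"ormander vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how regular the solutions of subelliptic equations must be along the vector fields that define them. For an analytic H\"ormander system of step $r$, the solutions of a sum of squares, or of any maximally hypoelliptic operator, are Gevrey of order $H_r=1+\frac12+\dots+\frac1r$ along the fields, and the Gevrey vectors of order $s$ are Gevrey of order $s+H_r-1$. We find the corresponding exponents for commutators of every length and prove that all of them are optimal, for every $r$. The classical isotropic exponents are $r$ and $rs$.

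We then settle the conjecture of Taranto and of Fischer, Ruzhansky and Taranto that the Gevrey spaces defined by the fields and by the sub-Laplacian coincide. On a closed analytic manifold it holds if and only if the sub-Laplacian is elliptic. On stratified groups, the Riesz transforms of order $k$ have norm at most $C^kk!^{H_r-1}$, and this growth occurs on every free nilpotent group with at least three generators.
\end{abstract}

\section{Introduction}

In 1967 H\"ormander \cite{Hor} proved that a sum of squares of real vector fields
\[
\slp=-(X_1^2+\dots+X_m^2)
\]
is hypoelliptic if the commutators of length at most $r$ span every tangent space. Rothschild and Stein \cite{RS} later showed that the loss of smoothness, compared with the elliptic theory, disappears when derivatives are measured with the fields themselves. A solution gains only $2/r$ ordinary derivatives, but it gains two derivatives along the $X_j$. Operators of any order with this property are called \emph{maximally hypoelliptic}. They include the Rockland operators on stratified groups \cite{HN}; see \cite{AMY,Str} for the general theory.

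When the coefficients are analytic one asks how fast the derivatives grow with their order. For elliptic operators the answer is the theorem of iterates of Kotake and Narasimhan \cite{KN}, by which the powers of the operator control all derivatives. This paper gives the subelliptic answer in the intrinsic form of Rothschild and Stein.

\subsection{Gevrey regularity for sums of squares}

Baouendi and Goulaouic \cite{BG} found that $\partial_x^2+\partial_y^2+x^2\partial_t^2$ has non-analytic solutions. Derridj and Zuily \cite{DZ} proved that $\slp$ is hypoelliptic in the Gevrey class $G^s$ for $s\ge r$. More recently Derridj \cite{Der} and Tartakoff \cite{Tart} showed that the Gevrey vectors of order $s$ of $\slp$ belong to $G^{rs}$; a microlocal result is in \cite{CD}. These general theorems treat all directions alike. Finer information is known for particular families of operators, for which we refer to the survey \cite{BM}. The work closest to ours is that of Bove and Tartakoff \cite{BT}, who found optimal non-isotropic exponents for model operators. For the Baouendi--Goulaouic operator their exponent in the variable $x$ is $3/2$.

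\medskip\noindent\textbf{Original work.}\\
We show that this $3/2$ is the second harmonic number. For every analytic system of step $r$ and every maximally hypoelliptic operator $P$, a function $u$ with $Pu$ analytic satisfies locally
\[
|X_{j_1}\cdots X_{j_k}u|\le C^{k+1}k!^{H_r},\qquad H_r=1+\frac12+\dots+\frac1r ,
\]
and $H_r$ cannot be lowered. The order of regularity along the fields therefore grows like $\log r$, while the isotropic order grows like $r$. Along commutators of length $j$ the optimal exponent is $j(1+H_r-H_j)$. The case $j=r$ is the exponent of Derridj and Zuily.

Informally, the harmonic numbers arise as follows. In a product of $k$ commutators, let $a_j$ be the cost of one factor of length $j$. Moving a field through the product creates an error of size $ka_{j+1}/a_j$, and the maximal estimate absorbs errors of size $a_j^{1/j}$. Equating the two gives $a_j^{1/j}=k^{1/(j+1)}a_{j+1}^{1/(j+1)}$.

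\subsection{Sub-Laplacian Gevrey spaces}

In her study of wave equations on graded groups, Taranto \cite{Tar} met the functions for which $e^{D\slp^{1/(2s)}}u\in L^2$ for some $D>0$. She introduced the space $\gamma^s_\X$ of functions whose derivatives of order $k$ along the fields grow like $k!^s$, and conjectured that
\begin{equation}\label{conj}
u\in\gamma^s_\X\iff e^{D\slp^{1/(2s)}}u\in L^2\ \text{ for some }D>0 .
\end{equation}
Fischer, Ruzhansky and Taranto \cite{FRT} asked in which settings \eqref{conj} holds, with Gevrey hypoellipticity as the long-term goal. Both works prove the direct implication. They relate the converse to the growth in $k$ of the Riesz transforms of order $k$, and \cite{Tar} raises the same question for the derivatives of the heat kernel.

\medskip\noindent\textbf{Original work.}\\
We prove that the converse fails at every non-elliptic point. It becomes true after a loss in the Gevrey order, which lies between $1-1/r$ and $H_r-1$. Both values occur for every $r$, and in step two the loss is always $1/2$. We obtain the corresponding bounds for Riesz transforms and heat kernels. The equivalence \eqref{conj} is asserted in \cite{Tar,FRT} for $SU(2)$ and for the Heisenberg group. Our results contradict those assertions, and Remark \ref{error} locates the discrepancy.

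\subsection{Overview}

Section \ref{prelim} fixes the notation and Section \ref{main} states the results. Sections \ref{param} and \ref{proof1} prove the regularity theorem, and Section \ref{opt} proves its optimality. Sections \ref{mfd} and \ref{grp} treat the conjecture on manifolds and on stratified groups.

\section{Preliminaries}\label{prelim}

\subsection{H\"ormander systems and Gevrey spaces}

Let $M$ be a real-analytic manifold of dimension $n$ with a smooth positive density. Let $\X=\{X_1,\dots,X_m\}$ be real, real-analytic vector fields on $M$. For $J=(j_1,\dots,j_l)$ we write $X_J=X_{j_1}\cdots X_{j_l}$ and $|J|=l$. For $\alpha=(j_1,\dots,j_w)$ with $1\le w\le r$ we put
\[
Y_\alpha=[X_{j_1},[X_{j_2},\dots,X_{j_w}]\dots],
\]
and we call $w_\alpha=w$ the \emph{weight} of $\alpha$. We assume that $\X$ has \emph{step at most $r$}, that is, the $Y_\alpha$ span every tangent space. The step at a point is the least $r$ for which they span at that point. For a word $I=(\alpha_1,\dots,\alpha_k)$ in these letters we write $Y_I=Y_{\alpha_1}\cdots Y_{\alpha_k}$, $|I|=k$ and $w(I)=\sum_i w_{\alpha_i}$.

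Given $s\ge1$, we set
\begin{equation}\label{sigma}
\sigma_j=j(s+H_r-H_j)\quad(1\le j\le r),\qquad \sigma(I)=\sum_i\sigma_{w_{\alpha_i}} .
\end{equation}
Then $\sigma_{j+1}=\sigma_j+\sigma_j/j-1$, and $s+H_r-1=\sigma_1\le\dots\le\sigma_r=rs$.

Throughout, $P=\sum_{|J|\le\nu}p_JX_J$, where $\nu\ge1$ and the $p_J$ are complex-valued analytic functions.

\begin{definition}[Gevrey spaces]
A function $u\in C^\infty(M)$ belongs to one of the spaces below if on each compact set it satisfies the corresponding bounds for some $C$:
\begin{align*}
\gamma^s_\X:&\quad |X_Ju|\le C^{|J|+1}|J|!^s&&\text{for all }J,\\
\mathcal G^s_P:&\quad \|P^iu\|_{L^2}\le C^{i+1}(\nu i)!^s&&\text{for all }i,\\
\Gamma^s_\X:&\quad |Y_Iu|\le C^{|I|+1}|I|^{\sigma(I)}&&\text{for all }I.
\end{align*}
The usual Gevrey class is denoted by $G^s$.
\end{definition}

If $M$ is closed and $\slp$ is self-adjoint and non-negative, then $\mathcal G^s_\slp$ is the space on the right of \eqref{conj}; see \cite[Section 4.2]{Tar}.

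\subsection{Cauchy estimates}

Let $\omega\subset\R^n$ be bounded. In the next lemma all functions, and all coefficients of operators, are holomorphic and bounded by a fixed constant on a fixed complex neighbourhood of $\overline\omega$. The only exception is $f$, which is merely smooth.

\begin{lemma}\label{cauchy}
\begin{enumerate}[(i)]
\item Let $D_1,\dots,D_p$ be operators of order at most one, scalar or matrix-valued of fixed size. If at most $h$ of them have order one, then $|D_1\cdots D_pg|\le C^{p+1}h!$ on $\omega$.
\item Let $V_1,\dots,V_l$ be vector fields, $l\le k$, and $Z_i=V_i/a_i$ with constants $a_i\ge k$. Then on $\omega$
\[
|g_0Z_1g_1\cdots Z_lg_lf|\le C^{k+1}\max_{S\subset\{1,\dots,l\}}|Z_Sf|,
\]
where $Z_S$ is the ordered product of the $Z_i$ with $i\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we may assume $h\le p$. Apply Cauchy's inequality $h$ times, shrinking the neighbourhood by $c/h$ each time. For (ii), expand by the Leibniz rule. The coefficient of $Z_Sf$ is the function $g_0D_1g_1\cdots D_lg_l$, where $D_i=1$ for $i\in S$ and $D_i=Z_i$ otherwise. By (i) it is at most $C^{k+1}h!/k^h\le C^{k+1}$, where $h=l-|S|$.
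\end{proof}

Taking for $a_i$ the appropriate powers of $k$, we obtain the following facts. We have $G^s\subset\gamma^s_\X\subset\mathcal G^s_P$. The space $\Gamma^s_\X$ contains the analytic functions and is preserved by $P$. Finally, in a chart each $\partial_i$ is locally an analytic combination of the $Y_\alpha$, so the bounds defining $\Gamma^s_\X$ persist if $\partial_1,\dots,\partial_n$ are added as letters of weight $r$. In particular,
\begin{equation}\label{trivial}
\Gamma^s_\X\subset\gamma_\X^{s+H_r-1}\cap G^{rs}.
\end{equation}

\subsection{Maximally hypoelliptic operators}

Let $S^l_{\rm loc}$ be the space of those $u$ with $X_Ju\in L^2_{\rm loc}$ for all $|J|\le l$.

\begin{definition}[Maximal hypoellipticity]
The operator $P$ is \emph{maximally hypoelliptic} if, on every open set and for every $l\ge0$, the conditions $u\in L^2_{\rm loc}$ and $Pu\in S^l_{\rm loc}$ imply $u\in S^{l+\nu}_{\rm loc}$.
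\end{definition}

This holds for $\slp+\sum p_jX_j+p_0$ and for Rockland operators on stratified groups \cite{RS,HN,Str}. We shall use it in the following form, where $\|\cdot\|$ is the $L^2$-norm.

\begin{lemma}\label{maxlem}
Let $P$ be maximally hypoelliptic, $\omega\Subset M$, $q\ge1$ and $N=q\nu$. Then
\begin{equation}\label{max}
\max_{|J|\le N}b^{-|J|}\|X_Jv\|\le C\big(b^{-N}\|P^qv\|+\|v\|\big),\qquad b\ge1,\quad v\in C_c^\infty(\omega).
\end{equation}
\end{lemma}

\begin{proof}
Put $n_l=\max_{|J|\le l}\|X_Jv\|$. The definition and the closed graph theorem give $n_N\le C\sum_{i\le q}\|P^iv\|$. Integration by parts gives $n_l^2\le Cn_{l-1}n_{l+1}$, and hence $n_l\le Cn_0^{1-l/N}n_N^{l/N}$ for $l\le N$. This absorbs the intermediate powers of $P$, so that $n_N\le C(\|P^qv\|+\|v\|)$. Young's inequality now yields \eqref{max}.
\end{proof}

\section{Main results}\label{main}

\begin{theorem}[Subelliptic theorem of iterates]\label{A}
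Let $\X$ be an analytic system of step at most $r$, let $P$ be maximally hypoelliptic and let $s\ge1$.
\begin{enumerate}[(i)]
\item We have $\mathcal G^s_P\subset\Gamma^s_\X$. Consequently
\[
\gamma^s_\X\subset\mathcal G^s_P\subset\gamma_\X^{s+H_r-1}\cap G^{rs}.
\]
\item If $u\in L^2_{\rm loc}$ and $Pu\in\Gamma^s_\X$, then $u\in\Gamma^s_\X$. In particular, $u\in\gamma_\X^{H_r}$ whenever $Pu$ is analytic.
\end{enumerate}
\end{theorem}

All the exponents \eqref{sigma} are attained by a single function.

\begin{theorem}[Optimality]\label{B}
For each $r\ge2$ there is a system of four polynomial vector fields of step $r$ on $\R^{r+1}$, with commutators $T_j$ of weight $j=1,\dots,r$, whose sub-Laplacian has the following properties.
\begin{enumerate}[(i)]
\item For every $s\ge1$ there are $u\in\mathcal G^s_\slp$ and points $z_k\to0$ such that
\begin{equation}\label{lower}
|T_j^ku(z_k)|\ge C^{-k}k!^{\sigma_j}\qquad\text{for }1\le j\le r\text{ and all large }k.
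\end{equation}
\item There is a solution of $\slp u=0$ near $0$ which satisfies \eqref{lower} with $s=1$.
\item If $r\ge3$, then for every $\theta\ge1$ there is a smooth $u$ near $0$ such that $\slp u\in\gamma^\theta_\X$, while $u$ is not in $\gamma^\theta_\X$ on any neighbourhood of $0$.
\end{enumerate}
\end{theorem}

By (iii), Theorem \ref{A}(ii) would be false with the spaces $\gamma^\theta_\X$ in place of $\Gamma^s_\X$, however large $\theta$ is. The next result shows that some loss occurs for every non-elliptic system.

\begin{theorem}[Unavoidable loss]\label{C}
Let $P$ be maximally hypoelliptic, and suppose that $P|_{C_c^\infty}$ has a self-adjoint extension in $L^2(M)$, again denoted by $P$. Suppose that the step at $x_0$ is $r\ge2$, and let $s\ge1$. Then there is $u\in\Dom e^{|P|^{1/(\nu s)}}$ which is not in $\gamma^\theta_\X$ on any neighbourhood of $x_0$, for any $\theta<s+1-1/r$.
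\end{theorem}

The number $1-1/r$ is also optimal; see Proposition \ref{grushin}.

\begin{corollary}\label{D}
\begin{enumerate}[(i)]
\item Let $M$ be closed, let $\slp$ be self-adjoint and non-negative, and let $s\ge1$. Then \eqref{conj} holds if and only if $\slp$ is elliptic. If the largest step on $M$ is two, then $\mathcal G^s_\slp\subset\gamma^\theta_\X$ if and only if $\theta\ge s+\frac12$.
\item In step two, every maximally hypoelliptic operator is hypoelliptic in $\gamma^\theta_\X$ for $\theta\ge\frac32$, in the sense of Theorem \ref{A}(ii). The number $\frac32$ cannot be lowered in general.
\end{enumerate}
\end{corollary}

We denote by $\mathbb F_{m,r}$ the free nilpotent Lie group of step $r$ with $m$ generators.

\begin{theorem}[Riesz transforms and heat kernel]\label{E}
Let $G$ be a stratified group of step $r\ge2$, with homogeneous dimension $Q$ and Carnot--Carath\'eodory norm $|\cdot|$. Let $\X$ be a basis of its first layer and let $k\ge1$.
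\begin{enumerate}[(i)]
\item If $\mathcal R$ is a positive Rockland operator of degree $\nu$, then
\[
C^{-k}k!^{1-1/r}\le M_k:=\max_{|J|=k}\|X_J\mathcal R^{-k/\nu}\|_{L^2\to L^2}\le C^kk!^{H_r-1}.
\]
\item The heat kernel $h_t$ of $\slp$ satisfies, for $|J|=k$,
\[
|X_Jh_t(g)|\le C^kk!^{H_r-1/2}\,t^{-(Q+k)/2}e^{-c|g|^2/t}.
\]
\item If $G=\mathbb F_{m,r}$ with $m\ge3$ and $\mathcal R=\slp$, then both upper bounds are sharp:
\[
M_k\ge C^{-k}k!^{H_r-1},\qquad \|X_3^kh_1\|_{L^1}\ge C^{-k}k!^{H_r-1/2}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{error}
The proofs of \eqref{conj} in \cite[Sections 4.3.3 and 4.4.2]{Tar} and in \cite{FRT} rest on a bound $C^k$ for the Riesz transforms of order $k$. On the Heisenberg group one can see directly that this bound fails. In the Schr\"odinger representation, $X+iY$ acts as $\partial_x-x$ and $\slp$ as $-\partial_x^2+x^2$. The normalised Gaussian $\varphi_0$ is fixed by the second operator, whereas
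\[
\|(\partial_x-x)^k\varphi_0\|=\sqrt{2^kk!}\,.
\]
On the $l$-th Hermite function the $k$ factors produce $\sqrt{2^k(l+1)\cdots(l+k)}$. The argument in \cite{Tar} treats this as $C^k(l+1)^{k/2}$, which is not valid when $l$ is much smaller than $k$.
\end{remark}

\section{Parameter dependent estimates}\label{param}

We fix $q$ with $N=q\nu\ge r$. We work in an analytic chart containing the closure of $\omega_3$, where $\omega_t=\{|x|<t\}$, and we write $\|\cdot\|_t$ for the norm of $L^2(\omega_t)$. In this section and the next, $\partial_1,\dots,\partial_n$ are included among the $Y_\alpha$ as letters of weight $r$. Then
\begin{equation}\label{struct}
[Y_\alpha,Y_\beta]=\sum_{w_\gamma=\min(w_\alpha+w_\beta,\,r)}c_{\alpha\beta}^\gamma Y_\gamma
\end{equation}
with analytic coefficients. This follows from the Jacobi identity if $w_\alpha+w_\beta\le r$, and by expanding in the $\partial_i$ otherwise.

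Let $K\ge1$. We call a sequence $K\le a_1\le\dots\le a_r=a_{r+1}=\cdots$ \emph{admissible} if
\begin{equation}\label{adm}
Ka_{i+i'}\le a_ia_{i'}\qquad(1\le i,i'\le r).
\end{equation}
We say that a number $b$ \emph{controls level} $j\in\{1,\dots,r\}$ if
\begin{equation}\label{control}
Ka_{i+1}\le b\,a_i\qquad\text{for all }i\ge j.
\end{equation}
In this case $b\ge K$, and every larger number also controls level $j$. A word has \emph{level $j$} if all its letters have weight at least $j$.

For an admissible sequence we put $Z_\alpha=Y_\alpha/a_{w_\alpha}$ and define $Z_I$ accordingly. For $u$ smooth near $\overline\omega_3$, and for fixed $j$ and $l$, we set
\begin{align*}
A_l(u,t)&=\max_{|I|\le l}\|Z_Iu\|_t,\\
B(b,t)&=\max\big\{b^{-|J|}\|X_JZ_Iu\|_t:\ |J|\le N,\ |I|\le l,\ I\text{ of level }j\big\}.
\end{align*}
The constants in this section depend only on $\X$, $r$, $P$, $q$ and the chart.

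\begin{lemma}\label{comm}
There are $\varepsilon_0,C>0$ such that the following holds if $\varepsilon\le\varepsilon_0$, $|I|\le l\le\varepsilon K$ and $t\le3$.
\begin{enumerate}[(i)]
\item If $I'$ is obtained by deleting one letter $\alpha$ from $I$, then $\|Z_Iu-Z_\alpha Z_{I'}u\|_t\le CA_{l-1}(u,t)$.
\item If $I$ has level $j$ and $b$ controls level $j$, then $\|[b^{-N}P^q,Z_I]u\|_t\le C\varepsilon B(b,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (ii). Here $Z$ stands for any $Z_\alpha$ with $w_\alpha\ge j$. By \eqref{struct}, \eqref{adm} and \eqref{control}, each commutator $[Z,Z']$ or $[Z,b^{-1}X_i]$ has the form
\begin{equation}\label{small}
K^{-1}\sum_{w_\gamma\ge j}\vartheta_\gamma c_\gamma Z_\gamma ,
\end{equation}
where the $\vartheta_\gamma\in[0,1]$ are constants and the $c_\gamma$ belong to a fixed finite set of analytic functions.

Call a \emph{monomial} a formal product of at most $N$ factors, each of type $Z$ or $b^{-1}X_i$. There are finitely many monomials. To commute $Z_\alpha$ with a monomial $\mathfrak m$, we replace each factor in turn by \eqref{small} and move $c_\gamma$ to the left by the Leibniz rule. In doing so $c_\gamma$ is differentiated fewer than $N$ times. Hence, for any function $c$,
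\[
[Z_\alpha,c\,\mathfrak m]=K^{-1}\Big(\frac K{a_{w_\alpha}}(Y_\alpha c)\,\mathfrak m+c\sum_{\mathfrak m'}g_{\alpha,\mathfrak m,\mathfrak m'}\,\mathfrak m'\Big).
\]
The functions $g$ are holomorphic and bounded on a fixed complex neighbourhood of $\overline\omega_3$, uniformly in all parameters. Each $\mathfrak m'$ that occurs is no longer than $\mathfrak m$, and has at most one more factor of type $Z$. Thus $K\ad Z_\alpha$ acts on vectors of coefficients as a first order system to which Lemma \ref{cauchy}(i) applies.

The operator $R=b^{-N}P^q$ is a combination of monomials with no factor of type $Z$, with uniformly bounded holomorphic coefficients. It follows that a $p$-fold commutator $\ad Z_{\alpha_1}\cdots\ad Z_{\alpha_p}R$ is a combination of monomials with at most $p$ factors of type $Z$, with coefficients bounded by $C(C/K)^pp!$.

A bounded number of further uses of \eqref{small} moves the factors of type $Z$ to the right without increasing their number. Each of these monomials is therefore a combination, with bounded coefficients, of operators $b^{-|J|}X_JZ_{I''}$ with $|J|\le N$, $|I''|\le p$ and $I''$ of level $j$.

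We now use the identity
\begin{equation}\label{leib}
[Z_I,R]=\sum_{S\ne\emptyset}\big((\ad Z)_SR\big)Z_{S^c},
\end{equation}
where $S$ runs over the subsets of the positions in $I$ and all products are ordered. If $|S|=p$, then $|I''|+|S^c|\le l$. For small $\varepsilon_0$ we conclude that
\[
\|[Z_I,R]u\|_t\le C\sum_{p\ge1}\binom lp\Big(\frac CK\Big)^pp!\,B(b,t)\le C\sum_{p\ge1}(C\varepsilon)^pB(b,t)\le C'\varepsilon B(b,t).
\]

For (i), write $Z_I=Z_{I_1}Z_\alpha Z_{I_2}$ and apply \eqref{leib} to $[Z_{I_1},Z_\alpha]$. By the same argument, which now needs only \eqref{adm}, a $p$-fold commutator of $Z_\alpha$ is a combination of single fields $Z_\gamma$ with coefficients bounded by $C(C/K)^pp!$. All the resulting words have length at most $l-1$, and the sum over $p$ is estimated as before.
\end{proof}

We localise by the nested neighbourhoods of Morrey and Nirenberg \cite{MN}.

\begin{proposition}\label{transfer}
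There are $\varepsilon\in(0,\varepsilon_0]$, with $\varepsilon\le\frac12$, and $C>0$ with the following property. If $1\le k\le\varepsilon K$, $0\le l\le k$, $1\le t\le2$ and $b$ controls level $j$, then
\[
B(b,t)\le CD,\qquad\text{where }D=A_l\big(b^{-N}P^qu,t+\tfrac1k\big)+A_l\big(u,t+\tfrac1k\big).
\]
\end{proposition}

\begin{proof}
For $i\ge0$ put $t_i=t+(1-2^{-i})/k$ and $\beta_i=2^ib$. Choose $\chi_i\in C_c^\infty(\omega_{t_{i+1}})$ equal to $1$ on $\omega_{t_i}$, with derivatives of order $p\le N$ bounded by $C(2^ik)^p$. We have $2^ik/\beta_i\le k/K\le\varepsilon$. Therefore $[\beta_i^{-N}P^q,\chi_i]$ is a combination of the operators $\beta_i^{-|J|}X_J$, $|J|<N$, with coefficients bounded by $C\varepsilon$.

Apply \eqref{max}, with parameter $\beta_i$, to $v=\chi_iZ_Iu$. We have
\[
P^qv=\chi_iZ_IP^qu+\chi_i[P^q,Z_I]u+[P^q,\chi_i]Z_Iu .
\]
Since $\beta_i$ controls level $j$, Lemma \ref{comm}(ii) gives
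\[
B(\beta_i,t_i)\le CD+C\varepsilon B(\beta_i,t_{i+1})\le CD+2^NC\varepsilon B(\beta_{i+1},t_{i+1}).
\]
Fix $\varepsilon$ so that $2^NC\varepsilon\le\frac12$. The sequence $B(\beta_i,t_i)$ is bounded, because $u$ is smooth. Iterating, we obtain $B(b,t)\le2CD$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{proof1}

\begin{proof}[Proof of Theorem \ref{A}]
Given $k\ge1$, we take $\varepsilon$ from Proposition \ref{transfer} and choose
\[
K=k/\varepsilon,\qquad b_j=K^{s+H_r-H_j},\qquad a_j=b_j^{\,j}=K^{\sigma_j}\qquad(1\le j\le r).
\]
Then $b_1\ge\dots\ge b_r=K^s\ge K$, and $Ka_{i+1}=b_ia_i$ for $i<r$. Hence $b_j$ controls level $j$. The sequence is admissible, since for $i'\le i$ we have $a_{i+i'}\le a_i(b_{i'}/K)^{i'}\le a_ia_{i'}/K$.

Let $I$ be a word of length $l$, with $1\le l\le k$. Let $\alpha$ be a letter of $I$ of \emph{smallest} weight, say $j$, and let $I'$ be the word that remains after deleting it. Then $I'$ has level $j$. Moreover $Z_\alpha=b_j^{-j}Y_\alpha$ is a combination, with bounded coefficients, of the operators $b_j^{-|J|}X_J$ with $|J|\le j\le N$. We move $Z_\alpha$ to the front by Lemma \ref{comm}(i), and estimate $Z_\alpha Z_{I'}u$ by Proposition \ref{transfer} with $b=b_j\ge K^s$. For $1\le t\le2$ this gives
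\begin{equation}\label{rec}
A_l(u,t)\le CA_{l-1}\big(K^{-sN}P^qu,t+\tfrac1k\big)+CA_{l-1}\big(u,t+\tfrac1k\big).
\end{equation}
Using \eqref{rec} $k$ times, we find
\[
A_k(u,1)\le(2C)^k\max_{0\le i\le k}K^{-sNi}\|P^{qi}u\|_{2}.
\]
We apply this with $k+n$ in place of $k$. The $\partial_i$ are among the letters, so the Sobolev embedding on $\omega_1$ yields, for $|I|=k\ge1$,
\begin{equation}\label{key}
\sup_{\omega_1}|Y_Iu|\le C^kk^{\sigma(I)}\max_{0\le i\le q(k+n)}k^{-s\nu i}\|P^iu\|_{L^2(\omega_2)} .
\end{equation}
If $u\in\mathcal G^s_P$, the maximum is at most $C^k$. Together with \eqref{trivial}, this proves (i).

In (ii), the function $u$ lies in every $S^l_{\rm loc}$ and is therefore smooth. Since $P^qu\in\Gamma^s_\X$, we have $A_k(P^qu,2)\le C_1^k$. Thus \eqref{rec} gives $A_l(u,t)\le CC_1^k+CA_{l-1}(u,t+1/k)$ whenever $t+1/k\le2$. Hence $A_k(u,1)\le C_2^k$, and the Sobolev embedding shows as before that $u\in\Gamma^s_\X$.
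\end{proof}

For special systems a smaller admissible sequence can be used.

\begin{proposition}\label{grushin}
Let $r\ge2$ and $\X=\{\partial_x,\,x^{r-1}\partial_y\}$ on $\R^2$. If $P$ is maximally hypoelliptic and $s\ge1$, then $\mathcal G^s_P\subset\gamma_\X^{s+1-1/r}$.
\end{proposition}

\begin{proof}
Take $a_j=K\rho^j$ with $\rho=K^{s-1/r}$. This sequence is admissible, $a_1=K^{s+1-1/r}$ controls level $1$, and $a_r^{1/r}=K^s$ controls level $r$. Words of length $l$ whose smallest weight is $1$ or $r$ are therefore bounded by the right side of \eqref{rec}, as above.

In any other word, we move a letter $\alpha$ of weight $j$, $1<j<r$, to the front. The field $Z_\alpha$ is a constant multiple of $(\rho x)^{r-j}a_r^{-1}\partial_y$, while $a_1^{-1}X_2=(\rho x)^{r-1}a_r^{-1}\partial_y$. Hence, pointwise,
\[
|Z_\alpha v|\le C|a_1^{-1}X_2v|+\tfrac12|a_r^{-1}\partial_yv|.
\]
For $v=Z_{I'}u$, the first term has just been estimated, and the norm of the second is at most $\frac12A_l(u,t)$. Thus \eqref{rec} holds, and we conclude as before.
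\end{proof}

\section{Optimality of the exponents}\label{opt}

\subsection{The model operator}

Let $d=r-1$. On $\R^{r+1}$ we use the coordinates $(x_1,\dots,x_d,t,y)$, with the convention $x_0=1$, and we set
\[
X_1=\sum_{i\text{ odd}}x_{i-1}\partial_{x_i},\qquad X_2=\sum_{i\text{ even}}x_{i-1}\partial_{x_i},\qquad X_3=x_d\partial_t,\qquad X_4=\partial_y ,
\]
where $1\le i\le d$. These fields are homogeneous of degree one for the dilations $\delta_\rho$ which give $x_i$, $t$, $y$ the weights $i$, $r$, $1$. Hence all commutators of length greater than $r$ vanish.

The fields $T_j=x_{r-j}\partial_t$ are commutators of weight $j$. Indeed $T_1=X_3$, and $T_{j+1}$ is the bracket of $X_1$ or $X_2$ with $T_j$. In particular $T_r=\partial_t$.

The matrices $A$, $B$ of $X_1$, $X_2$ in the variables $x_0,\dots,x_d$ satisfy $A^2=B^2=0$. Hence the alternating commutators $A$, $[B,A]$, $[A,[B,A]],\dots$ are non-zero multiples of $(AB)^pA$ or of $(BA)^p-(AB)^p$. The one of length $l\le d$ corresponds to a non-zero multiple of a field
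\[
\partial_{x_l}+\sum_{i>l}c_{il}x_{i-l}\partial_{x_i}.
\]
Thus $X_1,X_2$ satisfy H\"ormander's condition on $\R^d$, and the whole system has step $r$.

Consider on $\R^d$ the operator
\[
S=-X_1^2-X_2^2+x_d^2 .
\]
It is related to $\slp$ by
\begin{equation}\label{sep}
\slp\big(e^{i\rho^rt}\phi(\delta_\rho x)\big)=\rho^2e^{i\rho^rt}(S\phi)(\delta_\rho x).
\end{equation}
The flows of $X_1,X_2,X_3$ preserve Lebesgue measure and act on the functions $e^{it}\phi(x)$. This defines a unitary representation $\pi$ of $\mathbb F_{3,r}$ on $L^2(\R^d)$, in which the generators act as $X_1$, $X_2$, $ix_d$ and the sub-Laplacian acts as $S$. It is irreducible, because it contains all the multiplications by $e^{i\xi\cdot x}$ and the flows are transitive on $\R^d$. The image of the enveloping algebra consists of all differential operators with polynomial coefficients, so the smooth vectors are the Schwartz functions.

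The image of a sub-Laplacian in a non-trivial irreducible representation is an automorphism of the space of smooth vectors, and it has discrete positive spectrum with smooth eigenvectors \cite{HN,HJL,FR}. Moreover, the quadratic form of $S$ is a Dirichlet form. Hence $S^{-1}$ preserves positivity, and the lowest eigenvalue $E>0$ has a non-negative eigenfunction $\psi\in\mathcal S(\R^d)$. By Bony's strong maximum principle \cite{Bony}, a smooth non-zero $\phi\ge0$ with $S\phi\ge0$ is everywhere positive. In particular $\psi>0$.

\subsection{Slow decay of positive solutions}

The next lemma is proved with a chain of Harnack inequalities on balls of variable size, as in Shen's lower bounds for Schr\"odinger operators \cite{Shen}. The weight $\mu$ below plays the role of the effective symbol in Christ's phase space metric \cite{Ch}. For $r=3$, a partial Fourier transform turns $S$ into Simon's operator $-\Delta+x_1^2x_2^2$ \cite{Sim}.

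\begin{lemma}\label{decay}
Let $\phi>0$ be smooth on $\R^d$, and suppose that $S\phi=E'\phi$ outside a compact set, for some $E'\in\R$. Put $\beta_j=k^{H_r-H_j}$. For large $k$ there are points $p_k\in\R^d$ such that
\[
\phi(p_k)\ge e^{-Ck},\qquad (p_k)_{r-j}\ge\beta_j^{\,j}\quad(1\le j\le r),\qquad \delta_{1/k}p_k\to0 .
\]
\end{lemma}

\begin{proof}
Let $\mu(x)=\max_{0\le l\le d}|x_l|^{1/(r-l)}\ge1$. We first show that there are $c,R>0$ such that
\begin{equation}\label{harnack}
\phi(e^{\tau X_i}x)\ge c\,\phi(x)\qquad\text{if }x_1\ge R,\quad|\tau|\le1/\mu(x),\quad i=1,2.
\end{equation}
The flows of $X_1,X_2$ define a right action of $\mathbb F_{2,r}$ on $\R^d$. Fix $x$, write $\mu=\mu(x)$, and put $\Phi(g)=\phi(x')$ with $x'=x\cdot\delta_{1/\mu}g$. If $|g|\le2$, then $x'$ is reached from $x$ in time at most $2/\mu$ along a path with $|\dot x_l|\le|x_{l-1}|$. Hence $x_1'\ge x_1-2$ and, by induction on $l$, $|x_l'|\le C\mu^{r-l}$.

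Let $\widetilde X_1,\widetilde X_2$ be the generators of $\mathbb F_{2,r}$. For large $R$ we have on the ball $|g|\le2$
\[
(\widetilde X_1^2+\widetilde X_2^2)\Phi=V\Phi,\qquad V=\mu^{-2}\big((x_d')^2-E'\big),
\]
and $V$ is bounded independently of $x$. By the Harnack inequality of \cite{CGL}, a positive solution of such an equation satisfies $\Phi(g)\ge c\,\Phi(e)$ for $|g|\le1$, where $c$ depends only on the group and on the bound for $V$. This gives \eqref{harnack}.

Now put $\ell_i=k/\beta_{r-i}$ for $1\le i\le d$, and $\xi_l=\beta_{r-l}^{\,r-l}$ for $0\le l\le d$. Then
\[
k^{1-1/r}=\ell_1\ge\dots\ge\ell_d,\qquad \xi_0=1,\qquad \xi_l=\ell_l\,\xi_{l-1}.
\]
We travel from the origin in $d$ stages. In stage $i$ we follow, for time $\ell_i$, the field $X_1$ if $i$ is odd and $X_2$ if $i$ is even. After time $\tau$, this flow has added $\tau x_{l-1}$ to each $x_l$ with $l\equiv i\pmod 2$, $l\geq 1$, and has left the other coordinates unchanged. All coordinates are therefore non-negative and non-decreasing along the path.

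For $l\le i$ we have $\ell_i\xi_{l-1}\le\xi_l$. By induction, at the end of stage $i$,
\[
\xi_l\le x_l\le2^i\xi_l\quad(l\le i),\qquad x_l=0\quad(l>i).
\]
Thus $\mu\le2^r\beta_{r-i}$ throughout stage $i$. Since $\ell_i\beta_{r-i}=k$, each stage can be divided into $2^rk$ steps of the length allowed in \eqref{harnack}.

For large $k$ the first stage passes through $(R,0,\dots,0)$, and $x_1\ge R$ from then on. The end point $p_k$ therefore satisfies $\phi(p_k)\ge e^{-Ck}$. Finally $\xi_l\le\ell_1^{\,l}=o(k^l)$ for $l\ge1$, so $\delta_{1/k}p_k\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

\begin{proof}
Let $\phi$ be as in Lemma \ref{decay}. Let $\phi_h\ge\phi$, $h\ge1$, be Schwartz functions whose seminorms grow at most polynomially in $h$. With $\rho_h=h^s$, the function
\begin{equation}\label{series}
u(x,t)=\sum_{h\ge1}e^{-h}e^{i\rho_h^rt}\phi_h(\delta_{\rho_h}x)
\end{equation}
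is smooth. Let $z_k=(\delta_{1/\rho_k}p_k,0,0)$, so that $z_k\to0$. All the terms of the series for $i^{-k}T_j^ku(z_k)$ are positive. Keeping only the term $h=k$, we get
\[
|T_j^ku(z_k)|\ge e^{-k}\big(\rho_k^{\,j}(p_k)_{r-j}\big)^k\phi(p_k)\ge C^{-k}k^{j(s+H_r-H_j)k}.
\]
Thus \eqref{lower} holds for every function of the form \eqref{series}.

(i) Take $\phi_h=\phi=\psi$. By \eqref{sep},
\[
|\slp^lu|\le C\sum_he^{-h}(Eh^{2s})^l\le C^{l+1}(2l)!^s .
\]

(ii) Take $s=1$ and $\phi_h=\phi=\psi$, and multiply the $h$-th term by $e^{\sqrt E\,hy}$. The new series converges smoothly for $y<E^{-1/2}$, it is annihilated by $\slp$, and it is unchanged on $y=0$.

(iii) For $\theta<H_r$ we use (ii). Let $\theta\ge H_r$. Since $r\ge3$, we can choose $0<\eta<H_r-2+1/r$. Put $s=\theta-1+1/r-\eta$. Then $s>1$ and $\sigma_1>\theta$.

Let $\chi\ge0$ be a compactly supported function in $G^{1+\eta}(\R^d)$, equal to $1$ on $[-1,1]^d$. Let $\chi_0\ne0$ be smooth and supported in this cube, with $0\le\chi_0\le1$. We take
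\[
\phi_h=S^{-1}(\chi\circ\delta_{h^{-1/r}})\ \ge\ \phi=S^{-1}\chi_0>0 .
\]
These functions satisfy the conditions above. By \eqref{lower} with $j=1$, the function $u$ is not in $\gamma^\theta_\X$ near $0$. On the other hand, \eqref{sep} gives
\[
\slp u=\sum_he^{-h}h^{2s}\,F_h\circ\delta_{\lambda_h},\qquad F_h=e^{iht}\chi(x),\quad\lambda_h=h^{s-1/r}.
\]
Since $h^p\le2^pp!\,e^{h/2}$, the functions $e^{-h/2}F_h$ satisfy uniform $G^{1+\eta}$ bounds. By Lemma \ref{cauchy}(ii), $|X_JF_h|\le C^{l+1}l!^{1+\eta}e^{h/2}$ for $|J|=l$. Therefore
\[
|X_J\slp u|\le C^{l+1}l!^{1+\eta}\sum_he^{-h/2}h^{2s+(s-1/r)l}\le C_1^{l+1}l!^{\theta}.\qedhere
\]
\end{proof}

\section{Sub-Laplacian Gevrey spaces on manifolds}\label{mfd}

Bounds for all the $X_Ju$ control powers of commutators better than a count of derivatives suggests. This phenomenon goes back to Damlakhi and Helffer \cite{DH} and to Helffer and Mattera \cite{HM}. We need a pointwise form of it, for which we include a proof. From now on the letters $Y_\alpha$ are commutators only.

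\begin{proposition}\label{ballbox}
Every point has a neighbourhood on which, for some $C$, all smooth $u$ and all words with $|I|=k\ge1$,
\begin{equation}\label{bb}
\frac{|Y_Iu(x)|}{k!}\le C^k\max_{|J|\le w(I)}\frac{|X_Ju(x)|}{|J|!}.
\end{equation}
Consequently, if $\theta\ge1$ and $u\in\gamma^\theta_\X$, then locally $|Y_Iu|\le C^kk^{k+(\theta-1)w(I)}$, and $u\in G^{1+r(\theta-1)}$.
\end{proposition}

\begin{proof}
Here $e^{\tau X}$ denotes pull-back of functions by the flow of $X$. Let $\tau$ be a small parameter and put $U_\alpha=\tau^{w_\alpha}Y_\alpha$. If $w_\alpha<r$, then $[\tau X_j,U_\alpha]=U_{(j,\alpha)}$. If $w_\alpha=r$, this bracket is $\tau$ times an analytic combination of the $U_\beta$.

Thus $\ad(\tau X_j)$ acts on fields $\sum c_\alpha U_\alpha$ through a first order system $\tau X_j+\Sigma_j+\tau R_j(\tau,x)$ on the vector $(c_\alpha)$. Here $R_j$ is an analytic matrix, and $\Sigma_j$ is the shift with $\Sigma_j\mathbf e_\alpha=\mathbf e_{(j,\alpha)}$ for $w_\alpha<r$ and $\Sigma_j\mathbf e_\alpha=0$ for $w_\alpha=r$. We solve the corresponding transport equation along the flow of $X_j$. This shows that, for bounded $\zeta$, conjugation by $e^{\zeta\tau X_j}$ maps analytic combinations of the $U_\alpha$ to analytic combinations, and that at $\tau=0$ it acts on the coefficients by $e^{\zeta\Sigma_j}$.

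For $\alpha=(j_1,\dots,j_w)$ put $g_\alpha=e^{\tau X_{j_1}}\cdots e^{\tau X_{j_{w-1}}}$. With one small variable $z_\alpha$ for each letter, and the factors in a fixed order, let
\[
\mathcal E(\tau,z)=\prod_\alpha g_\alpha\,e^{z_\alpha\tau X_{j_w}}g_\alpha^{-1},\qquad F_u(\tau,z)=(\mathcal E(\tau,z)u)(x).
\]
Then $F_u(\tau,0)=u(x)$. The field $\mathcal E^{-1}\partial_{z_\alpha}\mathcal E$ is a conjugate of $\tau X_{j_w}$ by a product of such flows. Hence
\[
\partial_{z_\alpha}F_u=\sum_\beta\Lambda_{\alpha\beta}(\tau,z,x)\,\tau^{w_\beta}F_{Y_\beta u},
\]
where the square matrix $\Lambda$ is analytic and independent of $u$.

At $\tau=0$, $z=0$, the row $\alpha$ of $\Lambda$ is $e^{\Sigma_{j_1}}\cdots e^{\Sigma_{j_{w-1}}}\mathbf e_{j_w}$. The span of the rows contains the vectors
\[
(e^{\Sigma_{j_1}}-1)\cdots(e^{\Sigma_{j_{w-1}}}-1)\mathbf e_{j_w}=\mathbf e_\alpha+\text{terms of higher weight}.
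\]
So $\Lambda$ is invertible for small $\tau$ and $z$. The fields $W_\beta=\sum_\alpha(\Lambda^{-1})_{\beta\alpha}\partial_{z_\alpha}$ have bounded holomorphic coefficients on a fixed polydisc in $(\tau,z)$, locally uniformly in $x$. They satisfy $W_\beta F_u=\tau^{w_\beta}F_{Y_\beta u}$. Iterating, we obtain
\begin{equation}\label{coef}
\tau^{w(I)}Y_Iu(x)=(W_IF_u)(\tau,0).
\end{equation}

Let $\mathsf m$ be the maximum in \eqref{bb}, and let $L$ be the number of flows in $\mathcal E$. For $l\le w(I)$, the coefficient of $\tau^l$ in the Taylor expansion of $F_u$ is a polynomial in $z$. By the multinomial formula it is bounded by $L^l\mathsf m$ on the unit polydisc. The Taylor polynomial $\widetilde F$ of $F_u$ of degree $w(I)$ in $\tau$ is therefore bounded by $2\mathsf m$ for complex $|\tau|\le1/(2L)$.

The $W_\beta$ do not differentiate in $\tau$. So, by \eqref{coef}, $Y_Iu(x)$ is the coefficient of $\tau^{w(I)}$ in $(W_I\widetilde F)(\tau,0)$. By Lemma \ref{cauchy}(i) this function is bounded by $C^kk!\,\mathsf m$ on a fixed disc. Since $w(I)\le rk$, Cauchy's inequality in $\tau$ gives \eqref{bb}.

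If $u\in\gamma^\theta_\X$, then $\mathsf m\le C^kk^{(\theta-1)w(I)}$, which gives the second assertion. The last one follows from Lemma \ref{cauchy}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\mathcal H=\Dom e^{|P|^{1/(\nu s)}}$, with the graph norm. By maximal hypoellipticity and the closed graph theorem, $\mathcal H$ embeds continuously in $C^\infty(M)$.

We use analytic privileged coordinates at $x_0$ \cite{Bel}. In these coordinates there are dilations $\delta_\lambda$ for which $x_n$ has weight $r$, and the fields $\lambda^{-1}(\delta_\lambda)_*X_j$ remain bounded in $C^\infty$ on compact sets as $\lambda\to\infty$.

Suppose that the theorem is false. By Proposition \ref{ballbox}, each $u\in\mathcal H$ is then in $G^\kappa$ near $x_0$ for some rational $\kappa\in(1,rs)$. For each such $\kappa$, fix a sequence of cut-off functions $\chi\in G^\kappa$, with $0\le\chi\le1$ and $\chi=1$ near $x_0$, whose supports shrink to $x_0$. Then $\mathcal H$ is a countable union of closed, convex, symmetric sets of the form
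\[
\big\{u:\ \|\partial_n^k(\chi u)\|\le A^{k+1}k!^\kappa\text{ for all }k\big\}.
\]
By Baire's theorem there are $\kappa<rs$, $\chi$ and $C$ such that
\begin{equation}\label{baire}
\|\partial_n^k(\chi u)\|\le C^{k+1}k!^\kappa\|u\|_{\mathcal H}\qquad(u\in\mathcal H,\ k\ge0).
\end{equation}

Fix a non-zero $\varphi\in C_c^\infty(\R^n)$. For large $\lambda$, let $v_\lambda$ be the multiple of $\varphi\circ\delta_\lambda$ with norm one in $L^2(dx)$. Then $\chi v_\lambda=v_\lambda$ and $\|Pv_\lambda\|\le C\lambda^\nu$. For some $c>0$ independent of $\lambda$, the unitary Fourier transform of $v_\lambda$ has norm at least $\frac12$ on the set $|\xi_n|\ge c\lambda^r$.

Let $u_\lambda$ be the spectral projection of $v_\lambda$ onto $|P|\le(R\lambda)^\nu$. Then
\[
\|u_\lambda-v_\lambda\|\le CR^{-\nu},\qquad \|u_\lambda\|_{\mathcal H}\le Ce^{(R\lambda)^{1/s}}.
\]
For a large fixed $R$, the Fourier transform of $\chi u_\lambda$ has norm at least $\frac14$ on $|\xi_n|\ge c\lambda^r$. Hence \eqref{baire} gives
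\[
(c\lambda^r)^k\le C^{k+1}k!^\kappa e^{(R\lambda)^{1/s}}.
\]
Taking $\lambda=k^s$ and letting $k\to\infty$, we obtain $rs\le\kappa$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Part (i) follows from Theorems \ref{A}(i) and \ref{C}, since $H_1-1=0$ and $H_2-1=1-\frac12$. For $r=2$ we have $\sigma_1=s+\frac12$ and $\sigma_2=2s=1+2(\sigma_1-1)$. Thus $\Gamma^s_\X=\gamma_\X^{s+1/2}$ by Proposition \ref{ballbox}, and part (ii) follows from Theorems \ref{A}(ii) and \ref{B}(ii).
\end{proof}

\section{Estimates on stratified Lie groups}\label{grp}

\begin{proof}[Proof of Theorem \ref{E}]
\textbf{(i), upper bound.} Let $f\in L^2(G)$ have $\mathcal R$-spectrum in $[0,k^\nu]$. We apply \eqref{key}, with $s=1$ and $P=\mathcal R$, to all left translates of $f$, and integrate the squares over $G$. This gives $\|X_Jf\|\le C^kk^{H_rk}\|f\|$ for $|J|=k$. By dilation, if $f$ has spectrum in $[0,\lambda^\nu]$, then
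\begin{equation}\label{bern}
\|X_Jf\|\le B_k\lambda^k\|f\|,\qquad B_k=C^kk!^{H_r-1}.
\end{equation}
Now let $f=\sum_if_i$ be a finite sum, where $f_i$ has $\mathcal R^{1/\nu}$-spectrum in $(2^{i-1},2^i]$. For $i\le i'$ we move one field from $f_{i'}$ to $f_i$ and use \eqref{bern}:
\[
|(X_Jf_i,X_Jf_{i'})|\le B_{k+1}B_{k-1}\,2^{-(i'-i)}\,2^{ik}\|f_i\|\,2^{i'k}\|f_{i'}\| .
\]
Schur's test gives $\|X_Jf\|^2\le3\cdot4^kB_{k+1}B_{k-1}\|\mathcal R^{k/\nu}f\|^2$. The bound follows by density.

\smallskip\noindent\textbf{(i), lower bound.} Let $T\ne0$ be a commutator of weight $r$. Let $f$ be a unit vector with spectrum in $[0,1]$, and put $n_l=\max_{|J|=l}\|X_Jf\|\le M_l$. By left invariance, \eqref{bb} holds uniformly on $G$. We apply it to $f\circ\delta_\lambda$, take $L^2$-norms and let $\lambda\to\infty$. Only the terms with $|J|=rk$ survive, and we obtain
\[
\frac{\|T^kf\|}{k!}\le C^k\frac{n_{rk}}{(rk)!}.
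\]
No non-zero function in $L^2(G)$ is invariant under the flow of $T$, so the spectral theorem gives $\|T^kf\|\ge\|Tf\|^k>0$. Hence $n_l\ge C^{-l}l!^{1-1/r}$ when $r$ divides $l$. Integration by parts gives $n_l^2\le n_{l-1}n_{l+1}$, so $n_{l+1}\ge n_1n_l$, and the bound extends to all $l$.

\smallskip\noindent\textbf{(ii)} The Gaussian upper bound for $h_t$ \cite{VSC} extends to complex times in a sector \cite[Section 3.4]{Dav}. Cauchy's formula therefore gives
\[
|\slp^ih_t(g)|\le C^{i+1}i!\,t^{-Q/2-i}e^{-c|g|^2/t}.
\]
We apply \eqref{key}, with $s=1$, to the translate of $h_{1/k}$ by $g$. The maximum in \eqref{key} is then at most $C^ke^{-ck|g|^2/2}$, so that
\[
|X_Jh_{1/k}(g)|\le C^kk^{H_rk}e^{-ck|g|^2/2}.
\]
It remains to use the identity $X_Jh_t=(kt)^{-(Q+k)/2}(X_Jh_{1/k})\circ\delta_{1/\sqrt{kt}}$.

\smallskip\noindent\textbf{(iii)} We regard the representation $\pi$ of Section \ref{opt} as one of $\mathbb F_{m,r}$, in which the generators after the third act as zero. The ground state $\psi$ is Lipschitz. By Lemma \ref{decay}, it is at least $\frac12e^{-Ck}$ on a Euclidean ball of radius $ce^{-Ck}$ about $p_k$, and $(p_k)_d\ge k^{H_r-1}$. Normalising $\|\psi\|=1$, we get
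\begin{equation}\label{moment}
\|x_d^k\psi\|\ge C^{-k}k!^{H_r-1}.
\end{equation}

The inequality $\|X_3^kf\|^2\le M_k^2(\slp^kf,f)$ holds also for test functions with values in a Hilbert space. We apply it to $f(g)=\varphi(\delta_\eta g)\pi(g)\psi$, where $0\ne\varphi\in C_c^\infty(G)$, and let $\eta\to0$. Each derivative falling on $\varphi$ carries a factor $\eta$, so in the limit $\|x_d^k\psi\|^2\le M_k^2E^k$. With \eqref{moment}, this is the first assertion.

For the second, we use the group Fourier transform at the representation $\pi\circ\delta_\rho$. It maps $X_3^kh_1$ to $(i\rho x_d)^ke^{-\rho^2S}$, and the norm of this operator is at most $\|X_3^kh_1\|_{L^1}$. Therefore
\[
\|X_3^kh_1\|_{L^1}\ge\rho^ke^{-E\rho^2}\|x_d^k\psi\| .
\]
We choose $\rho=\sqrt k$ and apply \eqref{moment}.
\end{proof}

\section{Conclusion and future work}

The spaces defined by the sub-Laplacian and by the vector fields differ whenever the operator is not elliptic, and the best comparison valid for all systems of step $r$ is
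\[
\gamma^s_\X\subset\mathcal G^s_\slp\subset\gamma_\X^{s+H_r-1}.
\]
For the sub-Laplacian wave equations of \cite[Chapter 3]{Tar}, a solution with values in $\mathcal G^s_\slp$ is thus Gevrey of order $s+H_r-1$ along the fields. The following questions are not answered here.
\begin{itemize}
\item For a given system of step $r\ge3$, which number in $[1-1/r,\,H_r-1]$ is the exact loss? The free groups with two generators are a natural first case. The proof of Lemma \ref{decay} suggests an answer in terms of the metric of \cite{Ch}.
\item Is $H_r$ the optimal exponent for operators $\sum X_j^2+X_0$, in which the drift has weight two, and what replaces it on graded groups that are not stratified?
\end{itemize}

\end{document}
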